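# Quantum Source Compression with Side Information: Exact Rates and Uncomputability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal rate for compressing a quantum source has been unknown even when the side information at the decoder is classical. We determine it, with free entanglement between sender and receiver, for arbitrary classical or quantum side information that the decoder may consume. We also obtain the full entanglement-assisted Slepian–Wolf region of every classical-quantum source. The formulas are single-letter, and they close a gap left by Khanian and Winter. We then prove that no algorithm can evaluate these rates, even to within one qubit, so their auxiliary system admits no computable dimension bound. Finally, we prove that the optimal sum rate for entanglement-assisted distributed compression of two quantum sources is uncomputable. Hence the fully quantum Slepian–Wolf problem with free entanglement has no computable solution. The direct parts use state redistribution, the converses use a dimension-independent rounding of channels, and the impossibility results use $\mathrm{MIP}^*=\mathrm{RE}$.

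## I. Introduction

Two separated encoders can compress correlated classical sources $X$ and $Y$ exactly when
$$R_1\ge H(X|Y),\qquad R_2\ge H(Y|X),\qquad R_1+R_2\ge H(XY),$$
as Slepian and Wolf showed [1]. If the second encoder is only a helper, the conditions become $R_1\ge H(X|U)$ and $R_2\ge I(U;Y)$, where $U$ is generated from $Y$ and has a bounded alphabet [2], [3]. Both regions can be evaluated to any accuracy.

The quantum theory is less complete. Devetak and Winter solved classical compression with quantum side information [4]. State merging solves distributed quantum compression when classical communication is free [5]. Hsieh and Watanabe [6] used channel simulation to solve the helper problem whenever the helper is quantum. Their work leaves three matters open:

- A quantum source with a classical helper is unsolved, even if the decoder receives all of the helper's data.
- Their fully quantum theorems require the decoder to preserve the helper's message as well as the source, a requirement they expected to be unavoidable.
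- Multi-terminal extensions are missing, and so are dimension bounds for quantum auxiliary systems.

The best results on the first matter are due to Khanian and Winter [7]. For a quantum source $A$ with classical side information $Y$, they bounded the entanglement-assisted rate $Q$ by
$$\tfrac12\big[H(A)+H(A|Y)-\widetilde I_0\big]\le Q\le\tfrac12\big[H(A)+H(A|Y)-I_0\big].\tag{1}$$
Here $I_0$ is an optimization under an exact decoupling constraint, and $\widetilde I_0$ is the limit of its relaxations. They solved the problem for generic sources, but left open whether the bounds agree in general. Related formulas involving a limit of vanishing distortion appear in [8].

For two quantum sources, with all communication counted, inner and outer bounds were given in [9]. Horodecki, Oppenheim and Winter expressed the entanglement-assisted sum rate through a multi-letter quantity called mutual independence [10]. No way of evaluating it is known.

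Dimension bounds were studied by Beigi and Gohari [11]. Recent work shows that squashed entanglement and the quantum information bottleneck need not be attained in finite dimension [12], [13]. Those results leave room for computable approximate bounds. Nonlocal games have given undecidability results for multiple access channels with entangled senders [14] and for a one-shot zero-error capacity [15]. Here we bring them to memoryless source coding with vanishing error.

Table I summarizes our results. Throughout, each quantum sender shares unlimited entanglement with the receiver.

**Table I. Entanglement-assisted source coding**

| Task | Previously | This paper |
|---|---|---|
| Quantum source, consumable quantum side information | Rate $\frac12I(A;R)$ achievable [9] | Exact rate (Theorem 1) |
| Quantum source, classical side information | Bounds (1) | Exact rate (Corollary 3), uncomputable (Theorem 7) |
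| One classical and one quantum source | Generic sources [7] | Exact region (Theorem 4), uncomputable (Theorem 7) |
| Two quantum sources | Multi-letter sum rate [10] | Uncomputable (Theorem 8) |

*Notations.* All systems are finite-dimensional, and logarithms are binary. Two states are $\epsilon$-close if half the trace norm of their difference is at most $\epsilon$. The symbol $f(\epsilon)$ denotes any function that depends only on the source and tends to zero with $\epsilon$.

Besides Uhlmann's theorem and Pinsker's inequality, we use two standard tools.

*Continuity* [16]. If two states on $AW$ are $\epsilon$-close, their values of $H(A|W)$ differ by at most $2\epsilon\log|A|+g(\epsilon)$. Here $g(\epsilon)=(1+\epsilon)\log(1+\epsilon)-\epsilon\log\epsilon$ is concave and increasing. The bound does not depend on $|W|$.

*State redistribution* [17]. Take many copies of a pure state on $WCBR$, where the sender holds $WC$ and the receiver holds $B$. With free entanglement, $C$ can be moved to the receiver, asymptotically preserving the global state, at the qubit rate
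$$\tfrac12I(C;R|B)=\tfrac12I(C;R|W).$$

Section II treats quantum side information, and Section III treats a classical helper. Section IV proves uncomputability. Section V discusses what remains open.

## II. Source Compression with Quantum Side Information

Let $\psi_{ABR}$ be a pure state. Alice holds $A^n$, the receiver Charlie holds $B^n$, and $R^n$ is the reference. This is the helper problem with no limit on the helper's rate. An $(n,\epsilon)$ code consists of:

- a pure state on $EE'$, shared by Alice and Charlie;
- Alice's encoding isometry $A^nE\to MW$, after which she sends $M$ and discards $W$;
- Charlie's decoding channel $ME'B^n\to\widehat A^n$.

The final state on $\widehat A^nR^n$ must be $\epsilon$-close to $\psi_{AR}^{\otimes n}$. Nothing is required of $B^n$.

A rate $R_1$ is achievable if, for all $\epsilon,\delta>0$ and all large $n$, some $(n,\epsilon)$ code has $\log|M|\le n(R_1+\delta)$. Let $Q(\psi)$ be the least achievable rate.

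Call two channels $\mathcal M:A\to W$ and $\mathcal M':B\to W$ *matched* if $\mathcal M(\psi_{RA})=\mathcal M'(\psi_{RB})$. Define
$$I_\cap(\psi)=\sup I(R;W),$$
where the supremum is over all $W$ and all matched pairs. This is a quantum version of Kolchinsky's Blackwell redundancy [18].

**Theorem 1.** *For every pure state $\psi_{ABR}$,*
$$Q(\psi)=\tfrac12\big[I(R;A)-I_\cap(\psi)\big].$$

A code yields only approximately matched channels, whose output dimension grows with $n$. The next lemma makes them exactly matched at a cost independent of that dimension.

**Lemma 2 (Rounding).** *Let $V_1,\dots,V_k$ be traceless operators on a Hilbert space $\mathcal H$ whose span is closed under adjoints. There is a constant $c$, depending only on these operators, with the following property. If a channel $\mathcal K:\mathcal H\to W$ satisfies $\|\mathcal K(V_i)\|_1\le\epsilon$ for all $i$, then some channel $\mathcal K':\mathcal H\to W$ satisfies $\mathcal K'(V_i)=0$ for all $i$ and $\|\mathcal K-\mathcal K'\|_\diamond\le c\epsilon$.*

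*Proof.* Let $\Pi$ be the Hilbert–Schmidt orthogonal projection onto the span. It commutes with taking adjoints, and its outputs are traceless. The Choi operator
$$F=\sum_{a,b}|a\rangle\langle b|\otimes\mathcal K\Pi(|a\rangle\langle b|)$$
is therefore Hermitian. Also $\|F\|_1\le c_1\epsilon$, with $c_1$ depending only on the $V_i$.

Put $d=\dim\mathcal H$ and $\xi=d\operatorname{Tr}_{\mathcal H}|F|$. Every positive operator $P$ on $\mathcal H\otimes W$ satisfies $P\le d\,I\otimes\operatorname{Tr}_{\mathcal H}P$. Hence $F\le|F|\le I\otimes\xi$, so the map $X\mapsto\operatorname{Tr}(X)\xi-\mathcal K\Pi(X)$ is completely positive. It follows that
$$\mathcal K'(X)=\frac{\mathcal K(X)-\mathcal K\Pi(X)+\operatorname{Tr}(X)\,\xi}{1+\operatorname{Tr}\xi}$$
is a channel. It vanishes on every $V_i$, and
$$\|\mathcal K-\mathcal K'\|_\diamond\le\|F\|_1+2\operatorname{Tr}\xi\le(2d+1)c_1\epsilon.\qquad\blacksquare$$

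### 1) Direct part

Fix a matched pair, with isometric extensions $U:A\to CW$ and $U':B\to WW'$. Alice applies $U$ to each copy and redistributes $C$ to Charlie. This takes the rate
$$\tfrac12I(C;R|W)=\tfrac12\big[I(R;A)-I(R;W)\big].$$

The vectors $U|\psi\rangle$ and $U'|\psi\rangle$ purify the same state on $RW$. Their purifying systems are $CB$ and $AW'$, respectively. By Uhlmann's theorem, a channel $CB\to AW'$ converts the first into the second. Charlie applies it to each copy and discards $W'$, which leaves $\psi_{AR}$.

### 2) Converse part

Consider an $(n,\epsilon)$ code, and let $\mathcal M_n:A^n\to W$ be the channel to Alice's discarded system. Her encoding is an isometry and $E$ is independent of the source, so
$$2\log|M|\ge I(R^n;M|W)=nI(R;A)-I(R^n;W).\tag{2}$$

Dilate the decoder to an isometry with environment $W'$. The final pure state purifies a state that is $\epsilon$-close to $\psi_{AR}^{\otimes n}$. By Uhlmann's theorem, after enlarging $W'$ if necessary, it is $\sqrt{2\epsilon}$-close to the image of $\psi^{\otimes n}$ under an isometry $B^n\to WW'$. Thus there is a channel $\mathcal M'_n:B^n\to W$ such that $\mathcal M_n(\psi_{RA}^{\otimes n})$ and $\mathcal M'_n(\psi_{RB}^{\otimes n})$ are $\sqrt{2\epsilon}$-close.

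Define a single-copy channel $\mathcal M_1$ as follows. Choose $J$ uniformly from $\{1,\dots,n\}$, place the input at position $J$, and prepare copies of $\psi$ at the other positions. Apply $\mathcal M_n$ and output
$$\widetilde W=(W,R_{\ne J},J).$$
Define $\mathcal M_1'$ from $\mathcal M_n'$ in the same way. Then $\mathcal M_1(\psi_{RA})$ and $\mathcal M_1'(\psi_{RB})$ are $\sqrt{2\epsilon}$-close. Since the copies are independent,
$$I(R^n;W)=\sum_{t=1}^nI(R_t;WR_{<t})\le nI(R;\widetilde W).\tag{3}$$

Let $\mathcal K$ be the channel on $A\oplus B$ that measures which summand is occupied and applies $\mathcal M_1$ or $\mathcal M_1'$ accordingly. For basis vectors $|a\rangle,|b\rangle$ of $R$, put
$$V_{ab}=\langle a|\psi_{RA}|b\rangle\oplus\big(-\langle a|\psi_{RB}|b\rangle\big).$$
These operators are traceless, $V_{ab}^\dagger=V_{ba}$, and $\|\mathcal K(V_{ab})\|_1\le2\sqrt{2\epsilon}$.

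Apply Lemma 2 and restrict $\mathcal K'$ to the two summands. This gives a matched pair $(\mathcal M,\mathcal M')$ with
$$\|\mathcal M-\mathcal M_1\|_\diamond\le f(\epsilon).\tag{4}$$
Continuity now gives $I(R;\widetilde W)\le I_\cap(\psi)+f(\epsilon)$. Together with (2) and (3), this proves Theorem 1. $\blacksquare$

## III. Quantum Source Compression with a Classical Helper

Suppose the helper Bob observes $y$ with probability $p(y)>0$, while Alice holds the $A$ part of a pure state $\psi^y_{AR_0}$. We describe this source by
$$|\psi\rangle=\sum_y\sqrt{p(y)}\,|y\rangle_B|y\rangle_{Y'}|\psi^y\rangle_{AR_0},\qquad R=Y'R_0.\tag{5}$$

It makes no difference whether Charlie receives $B^n$ or the classical string $Y^n$. He can always measure $B^n$. Conversely, measuring $Y'$ makes $B$ classical and leaves the target state $\psi_{AR}$ unchanged.

For the source (5), a channel $\mathcal M:A\to W$ belongs to a matched pair exactly when there are states $\sigma_y$ with
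$$\mathcal M(\psi^y_{AR_0})=\sigma_y\otimes\psi^y_{R_0}\quad\text{for all }y.\tag{6}$$
Call such a channel *admissible*. For an admissible channel, $I(R;W)=I(Y;W)$. Also $I(R;A)=H(A)+H(A|Y)$.

**Corollary 3.** *With full classical side information,*
$$Q=\tfrac12\Big[H(A)+H(A|Y)-\sup_{\mathcal M\text{ admissible}}I(Y;W)\Big].$$

The supremum is the quantity $I_0$ of [7], so the upper bound in (1) is always tight.

Now let Bob also compress. He sends a classical message $L$ at rate $R_2$, and Charlie must recover both $Y^n$ and $A^n$. The error is measured jointly with $R^n$.

**Theorem 4.** *The rate region is the closure of the set of pairs $(R_1,R_2)$ satisfying*
$$R_2\ge H(Y|C),\qquad 2R_1\ge K,\qquad 2R_1+R_2\ge K+H(Y)$$
*for some admissible channel with isometric extension $A\to CW$, where*
$$K=H(A)+H(A|Y)-I(Y;W).$$

The protocols below are those of [4] and [7]. The new part is the exact converse.

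### 1) Direct part

By time sharing, it suffices to achieve two corner points. The point $(K/2,H(Y))$ follows from Theorem 1.

For the other point, Alice sends $C$ without using side information. This takes the rate
$$\tfrac12I(C;BR)=\tfrac12\big[K+I(C;Y)\big].$$
By [4], a message of rate $H(Y|C)$ then lets Charlie decode $Y^n$. The measurement succeeds with high probability, so it negligibly disturbs the state. He finishes with the recovery channel from Theorem 1.

### 2) Converse part

Put $C_n=ME'$ and $K_n=nI(R;A)-I(R^n;W)$. The state on $C_nWB^nR^n$ is pure, and $E'$ is independent of the source. Hence
$$2\log|M|\ge I(C_n;B^nR^n)=I(C_n;Y^n)+I(C_n;R^n|W)=I(C_n;Y^n)+K_n.$$
Fano's inequality gives $\log|L|\ge H(Y^n|C_n)-nf(\epsilon)$. Adding the two bounds,
$$2\log|M|+\log|L|\ge K_n+nH(Y)-nf(\epsilon).$$

The code is also a code with full side information, so (3) and (4) apply. The channel $\mathcal M_1$ has complementary output $\widetilde C=(C_n,B_{\ne J},J)$, and
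$$H(Y^n|C_n)\ge\sum_tH(Y_t|C_nY_{\ne t})=nH(Y|\widetilde C),$$
$$K_n\ge n\big[I(R;A)-I(R;\widetilde W)\big].$$

By purity, $H(Y|\widetilde C)=-H(B|R\widetilde W)$. Both single-copy quantities therefore change by at most $f(\epsilon)$ when $\mathcal M_1$ is replaced by the admissible channel in (4). Letting $\epsilon\to0$ proves the theorem. $\blacksquare$

## IV. Uncomputability of the Optimal Rates

Sources are given to an algorithm as state vectors with algebraic amplitudes. We call a rate *uncomputable* if no algorithm, given a source, lists lower bounds whose supremum is that rate.

This also excludes approximation to within one qubit, or within any other constant. Indeed, the optimal rate for $\psi^{\otimes m}$ is $m$ times that for $\psi$. An approximation algorithm applied to tensor powers would thus produce convergent lower bounds.

*Relevant result on nonlocal games.* In the 3-colouring game of a graph $\Gamma$, two players each receive a vertex and return a colour in $\mathbb Z_3$. Equal vertices must receive equal colours, and adjacent vertices must receive different colours.

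**Theorem 5 ([19], [20]).** *From a Turing machine one can compute a graph $\Gamma$ with the following properties.*

1. *If the machine halts, there are projections $P_{v,c}$ on a nonzero finite-dimensional space with $\sum_cP_{v,c}=I$ for every vertex $v$, and $P_{u,c}P_{v,c}=0$ for every edge $uv$ and colour $c$.*
2. *If it does not halt, no sequence of finite-dimensional entangled strategies has all its losing probabilities tending to zero.*

This is $\mathrm{MIP}^*=\mathrm{RE}$ [19], whose games may be taken synchronous, combined with Harris's reduction to 3-colouring [20]. Culf and Mastel prove a version with a constant gap [21], which we do not need.

### A. An Entropic Test for Colourability

The following construction resembles the use of Kochen–Specker sets in [11]. Let $\Omega$ consist of all pairs $(v,c)$ and $(e,c)$, where $v$ is a vertex, $e$ an edge and $c$ a colour. Let $\mathcal T$ consist of the triples
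$$\{(v,0),(v,1),(v,2)\}\quad\text{and}\quad\{(u,c),(v,c),(e,c)\}\text{ for }e=uv.$$

Choose $T$ uniformly from $\mathcal T$, and then $X$ uniformly from $T$. A family of states $\{\rho_x\}_{x\in\Omega}$ on a system $W$ defines a joint state on $TXW$. For every family,
$$I(X;W)=\log3+I(T;W)-H(X|TW).\tag{7}$$
Define
$$d(\Gamma)=\inf\big[I(T;W)+H(X|TW)\big],$$
where the infimum is over all families. Constant families show that $d(\Gamma)\le\log3$.

**Lemma 6.** *If the machine halts, some family has $I(T;W)=H(X|TW)=0$. If it does not halt, $d(\Gamma)>0$.*

*Proof.* Suppose the machine halts, and let the projections act in dimension $m$. On the space of dimension $3m$, put
$$\widetilde P_{v,c}=\bigoplus_{r\in\mathbb Z_3}P_{v,c+r},\qquad\widetilde P_{e,c}=I-\widetilde P_{u,c}-\widetilde P_{v,c}\quad(e=uv).$$
These projections all have rank $m$, and they sum to $I$ on each triple. The family $\rho_x=\widetilde P_x/m$ has the required properties.

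Conversely, suppose $I(T;W)+H(X|TW)\to0$ along a sequence of families. By Pinsker's inequality, the averages $\frac13\sum_{x\in t}\rho_x$ for different triples $t$ approach one another in trace norm. Apply Lemma 2 to the channel that measures $x$ and prepares $\rho_x$, using the operators
$$\sum_{x\in t}|x\rangle\langle x|-\sum_{x\in t'}|x\rangle\langle x|,\qquad t,t'\in\mathcal T.$$
We obtain families in which every triple has exactly the same average $\sigma$. By continuity, $H(X|TW)$ still tends to zero.

Restrict $W$ to the support of $\sigma$, and set
$$N_x=\tfrac13\sigma^{-1/2}\rho_x\sigma^{-1/2},\qquad q(x,x')=\operatorname{Tr}\big(\sigma^{1/2}N_x\sigma^{1/2}N_{x'}\big)\ge0.$$
On each triple $t$, the operators $N_x$ form a POVM, and $\sum_{x,x'\in t}q(x,x')=1$. The sandwiched Rényi divergence $\widetilde D_2$ dominates the relative entropy [22], so
$$\sum_{x\in t}q(x,x)=2^{\widetilde D_2(\rho_{XW|t}\|I\otimes\sigma)}\ge2^{-H(X|W,T=t)}\longrightarrow1.$$
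Thus $q(x,x')\to0$ whenever $x$ and $x'$ are distinct members of a common triple.

Let the players share $(\sigma^{1/2}\otimes I)\sum_i|ii\rangle$. On vertex $v$, the first player measures $\{N_{v,c}\}_c$, and the second measures the transposed POVM. Their answer probabilities are $q((u,c),(v,c'))$. Every losing event involves two distinct members of a triple, so every losing probability tends to zero. By Theorem 5, the machine halts. $\blacksquare$

### B. A Quantum Source with a Classical Helper

**Theorem 7.** *The rate $Q$ is uncomputable, already for sources with classical side information. Consequently, no computable function of the source and of $\delta>0$ bounds the dimension of $W$ needed to approach the supremum in Corollary 3 within $\delta$.*

*Proof.* Let $A$ have orthonormal basis $\{|\!\perp\rangle\}\cup\{|x\rangle:x\in\Omega\}$, and let $R_0$ be a qubit. For a triple $t=\{x_0,x_1,x_2\}$ and $k\in\mathbb Z_3$, put
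$$|t,k\rangle=\frac1{\sqrt3}\sum_{j=0}^2e^{2\pi\mathrm ijk/3}|x_j\rangle.$$
The source has two kinds of labels, each occurring with probability $1/2$:

- $y=x$, distributed as $X$, with $|\psi^y\rangle=|x\rangle|0\rangle$;
- $y=(t,k)$, uniformly distributed, with $|\psi^y\rangle=\big(|\!\perp\rangle|0\rangle+|t,k\rangle|1\rangle\big)/\sqrt2$.

Let $\mathcal M$ be admissible. Write $\rho_x=\mathcal M(|x\rangle\langle x|)$ and $\sigma=\mathcal M(|\!\perp\rangle\langle\perp\!|)$. For $y=(t,k)$, the diagonal blocks of (6) give
$$\mathcal M(|t,k\rangle\langle t,k|)=\sigma_y=\sigma.$$
Averaging over $k$ shows that $\frac13\sum_{x\in t}\rho_x=\sigma$ for every $t$. Hence $I(T;W)=0$, and (7) gives
$$I(Y;W)=\tfrac12I(X;W)\le\tfrac12\big[\log3-d(\Gamma)\big].$$

If the machine halts, take the family from Lemma 6 and let $\sigma$ be its average. The channel that measures the basis of $A$ and prepares $\rho_x$ or $\sigma$ is admissible. It attains $I(Y;W)=\frac12\log3$.

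Put $r=\frac12[H(A)+H(A|Y)]-\frac14\log3$, a number computable from $\Gamma$. By Corollary 3, $Q=r$ if the machine halts, and $Q\ge r+d(\Gamma)/4>r$ otherwise. Listing convergent lower bounds on $Q$ would therefore let us recognize all nonhalting machines, which is impossible.

For fixed $|W|$, the admissible channels form a compact semialgebraic set with algebraic coefficients. The maximum of $I(Y;W)$ over this set is computable. A computable dimension bound would therefore make $Q$ computable. $\blacksquare$

The number $Q$ is the least value of $R_1$ in the region of Theorem 4. It is also the least value of $R_1$ when Bob is merely a rate-limited helper. Neither region can therefore be computed.

### C. Two Quantum Sources

Now Alice and Bob hold $A^n$ and $B^n$ from $\psi_{ABR}^{\otimes n}$. Each shares entanglement with Charlie, but they share none with each other beyond the source. They separately send quantum messages $M_A$ and $M_B$. Charlie must reproduce both systems, so that the final state is $\epsilon$-close to $\psi_{ABR}^{\otimes n}$.

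Let $Q_\Sigma(\psi)$ be the least achievable sum rate, and put $\Sigma(\psi)=H(A)+H(B)+H(R)$.

**Theorem 8.** *The sum rate $Q_\Sigma$ is uncomputable.*

We first bound $Q_\Sigma$ on both sides. We then embed a classical distribution in a pure source, and finally choose that distribution using $\Gamma$.

#### 1) Bounds on the sum rate

Define
$$\Delta(\psi)=\sup_{A\to W}\big[I(W;B)-I(W;R)\big],$$
where the supremum is over channels acting on $A$.

**Lemma 9.** *We have $2Q_\Sigma\ge\Sigma-\Delta$. If local channels $A\to W_A$ and $B\to W_B$ give $I(W_AW_B;R)=0$, then $2Q_\Sigma\le\Sigma-I(W_A;W_B)$.*

The relation to $I(W_A;W_B)$ is due to [10]. The single-letter step uses the Csiszár–Körner identity [23], and bounds of the same type appear in [24]. We include the proof for completeness.

*Proof.* For the direct part, dilate the channels to $A\to C_AW_A$ and $B\to C_BW_B$. Redistribute first $C_B$ and then $C_A$. Twice the total rate is
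$$I(C_B;AR)+I(C_A;RW_B|C_B)=\Sigma-I(W_A;W_B).$$
Here we used purity and $H(C_AC_B)=H(R)+H(W_AW_B)$. Charlie now holds a purification of the product state on $R$ and $W_AW_B$. He recovers $AB$ by Uhlmann's theorem.

For the converse, let $W_A,W_B$ be the systems discarded by the encoders. Let $C_A,C_B$ be the messages together with Charlie's corresponding shares of entanglement. Then
$$2\log|M_A|\ge I(C_A;B^nR^n)=nH(A)+H(C_A)-H(W_A),$$
and similarly for Bob. Also
$$H(C_A)+H(C_B)\ge H(C_AC_B)=H(R^nW_AW_B).$$

The decoded state is close to a pure state. Uhlmann's theorem and continuity therefore give $I(R^n;W_AW_B)\le nf(\epsilon)$. Combining these facts with data processing,
$$\begin{aligned}2\log(|M_A||M_B|)&\ge n\Sigma-I(W_A;W_B)-nf(\epsilon)\\&\ge n\Sigma-\big[I(W_A;B^n)-I(W_A;R^n)\big]-nf(\epsilon).\end{aligned}$$

Put $V_t=B_{<t}R_{>t}$, which is independent of the $t$-th copy. Telescoping gives
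$$I(W_A;B^n)-I(W_A;R^n)=\sum_t\big[I(W_AV_t;B_t)-I(W_AV_t;R_t)\big].$$
Each $W_AV_t$ can be generated by a channel on $A_t$. The sum is thus at most $n\Delta$. $\blacksquare$

#### 2) Embedding a classical distribution

Let $p_{XYZ}$ be a distribution with rational probabilities and $p(x)>0$ for all $x$. Define
$$\Delta(p)=\sup\big[I(W;Y)-I(W;Z)\big],$$
where $W$ is prepared in a state $\rho_x$ depending only on $x$, and the supremum is over all such families.

We would like to give $X,Y,Z$ to Alice, Bob and the reference. The difficulty is that the source must be pure, so the randomness that produces $(Y,Z)$ from $X$ must be stored somewhere. We give it to Alice, hidden among many decoys that are entangled with the reference. The use of decoys is similar in spirit to convex splitting [25].

**Lemma 10.** *From $p$ one can compute pure states $\psi_N$, $N\ge1$, with the following properties.*

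1. *For every family with $I(WY;Z)=0$, local channels on $\psi_N$ achieve $I(W_AW_B;R)=0$ and $I(W_A;W_B)=I(W;Y)$.*
2. *$\limsup_{N\to\infty}\Delta(\psi_N)\le\Delta(p)$.*

*Proof. Construction.* Write $(Y,Z)=(y(X,U),z(X,U))$, where $U$ is uniform on a finite set $\mathcal U$ and independent of $X$. Identify $\mathcal X\times\mathcal U$ with a cyclic group $\mathcal S$. Let $G$ have basis $|u,s\rangle$, with $u\in\mathcal U$ and $s\in\mathcal S$. Define the isometry
$$V|x\rangle|u,s\rangle=|y(x,u),s\rangle_{B_0}\,|z(x,u),\,s+(x,u)\rangle_{R_0}.$$

Let $|\Theta\rangle$ be the tensor product of $\sum_x\sqrt{p(x)}|x\rangle_X|x\rangle_{X'}$ with $N$ maximally entangled states on $G_iG_i'$. Set
$$|\psi_N\rangle=\frac1{\sqrt N}\sum_{j=1}^N|j\rangle_J|j\rangle_{J'}\,V_{X'G_j'\to B_0R_0}|\Theta\rangle.$$
In the $j$-th term, the remaining $N-1$ systems $G_i'$, in their original order, form a register $D$. The parties hold
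$$A=XG_1\cdots G_N,\qquad B=B_0J,\qquad R=R_0DJ'.$$

*Property 1.* Alice measures $X$ and prepares $\rho_x$. Bob measures $y$ and keeps the outcome. They discard everything else, which dephases $j,x,u$ and $s$.

Since $s$ is discarded, the second component of $R_0$ is uniform and independent of the remaining systems. The registers $D$ and $J'$ are also independent and maximally mixed. Thus $W_AW_BR$ is $WYZ$ together with independent noise in $R$.

*Property 2.* Fix a channel $A\to W$, and let $\theta$ on $WX'G_1'\cdots G_N'$ be its output on $\Theta$. A subscript $j$ will mean that $V$ is applied to $X'G_j'$. The marginal on $W$ does not depend on $j$. The index $j$ is classical in both the $WB$ and the $WR$ marginals. Hence
$$I(W;B)=\mathbb E_jI(W;B_0)_j,\qquad I(W;R)=\mathbb E_jI(W;R_0D)_j.\tag{8}$$

Since $\Delta(p)\ge0$, we may assume that $I(W;R)\le I(W;B)\le2\log|B_0|$. Adding $X'G_j'$ to $D$ increases its mutual information with $W$ by at most $2\log(|X||G|)$. Therefore
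$$I(W;X'G_1'\cdots G_N')_\theta\le\kappa:=2\log(|B_0||X||G|).$$
The constant $\kappa$ does not depend on $N$. The primed systems are mutually independent under $\theta$, so
$$\sum_jI(G_j';WX')\le\sum_jI(G_j';WX'G'_{<j})=I(G_1'\cdots G_N';W|X')\le\kappa.$$

Let $\tau$ be the maximally mixed state on $G$. By Pinsker's inequality,
$$\mathbb E_j\,\tfrac12\big\|\theta_{WX'G_j'}-\theta_{WX'}\otimes\tau\big\|_1\le\sqrt{\kappa/N}.$$
Put $\zeta=V(\theta_{WX'}\otimes\tau)V^\dagger$. Discard $D$ in (8), and apply continuity together with the concavity of $g$. This gives
$$I(W;B)-I(W;R)\le I(W;B_0)_\zeta-I(W;R_0)_\zeta+\eta_N,$$
where
$$\eta_N=2\sqrt{\kappa/N}\,\log(|B_0||R_0|)+2g\big(\sqrt{\kappa/N}\big)\longrightarrow0.$$

Finally, write $\theta_{WX'}=\sum_{x,x'}\theta_{xx'}\otimes|x\rangle\langle x'|$, and define $\rho_x=\theta_{xx}/p(x)$. For fixed $(u,s)$, different values of $x$ give different basis vectors of $R_0$. All terms with $x\ne x'$ therefore vanish when $R_0$ is traced out or measured. For the family $\{\rho_x\}$, it follows that
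$$I(W;B_0)_\zeta=I(W;Y),\qquad I(W;R_0)_\zeta\ge I(W;Z).$$
Thus $\Delta(\psi_N)\le\Delta(p)+\eta_N$. $\blacksquare$

#### 3) Proof of Theorem 8

Take $(T,X)$ from Section IV-A, and let $T'$ be an independent copy of $T$. For an integer $k\ge2$, put $\delta=1/k$. Using an independent coin, define
$$(Y,Z)=\begin{cases}(X,T')&\text{with probability }\delta,\\(\perp,T)&\text{with probability }1-\delta.\end{cases}$$
Call the resulting distribution $p_k$, and let $\psi_{k,N}$ be the sources given by Lemma 10. For every family, $I(W;Y)=\delta I(W;X)$.

*Suppose the machine halts.* The family in Lemma 6 has $I(T;W)=0$, so $Z$ is independent of $WY$ in both branches. It also has $I(W;Y)=\delta\log3$. Lemmas 9 and 10 give
$$2Q_\Sigma(\psi_{k,N})\le\Sigma(\psi_{k,N})-\frac{\log3}{k}\qquad\text{for all }k,N.\tag{9}$$

*Suppose it does not halt,* so that $d=d(\Gamma)>0$. Consider any family with $I(W;Y)>I(W;Z)$. It satisfies $I(W;Z)\le\delta\log|\Omega|$. The states on $ZW$ and $TW$ are $\delta$-close, and $Z$ and $T$ have the same distribution. Continuity therefore gives
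$$I(T;W)\le\delta\log|\Omega|+2\delta\log|\mathcal T|+g(\delta).$$
For sufficiently large $k$, the right side is at most $d/4$. By (7) and the definition of $d$,
$$I(W;Y)\le\delta\big[\log3-d+2I(T;W)\big]\le\delta\big[\log3-d/2\big].$$
Hence $\Delta(p_k)<(\log3)/k$. By Lemma 10, also $\Delta(\psi_{k,N})<(\log3)/k$ for sufficiently large $N$. Lemma 9 then shows that (9) fails for this pair $(k,N)$.

The machine is therefore nonhalting exactly when (9) fails for some $(k,N)$. The right side of (9) is computable. If convergent lower bounds on $Q_\Sigma$ could be listed, a search over all $(k,N)$ would recognize the nonhalting machines. This is impossible. $\blacksquare$

## V. Conclusion and Discussion

When the helper's rate is unlimited, the requirement in [6] that its message be preserved can be dropped. Doing so lowers the entanglement-assisted rate from $\frac12I(A;R)$ by exactly $\frac12I_\cap$. For classical side information, this settles the entanglement-assisted problem of [7].

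The resulting formula is single-letter, yet it cannot be evaluated by any algorithm. The obstacle is the dimension of its auxiliary system, which is uncomputably large even for approximate optimality.

For two quantum sources, Theorem 8 rules out every characterization that an algorithm could evaluate, whether single-letter or not. The identity $Q_\Sigma=\frac12\Sigma-I_{\mathrm{ind}}$ of [10] shows that mutual independence is uncomputable as well. Any entanglement-assisted multi-terminal problem that contains this one inherits the obstruction.

Two questions are not settled here. First, our protocols may consume entanglement at a rate with no computable bound, so the arguments do not decide whether the unassisted regions are computable. Second, the fully quantum helper regions of [6], under their original error criterion, lack the linear constraints that our reduction exploits. Whether those regions, or squashed entanglement, admit computable approximate dimension bounds remains open.
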